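\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}[1]{\mathrm e(#1)}
\DeclareMathOperator{\rk}{rk}
\title[Recurrence along factorial multiples of semigroups]
{Measurable recurrence along factorial multiples of multiplicative
semigroups of $\mathbb N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
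\subjclass[2020]{Primary 37A44; Secondary 11J87, 37B20}
\keywords{Sets of recurrence, van der Corput sets, multiplicative
semigroups, measure rigidity, Subspace Theorem}
\begin{document}

\begin{abstract}
Let $p$ and $q$ be distinct primes. We prove that
$\{k!\,p^mq^n:k,m,n\geq1\}$ is a set of measurable recurrence, and
indeed a van der Corput set. For $p=2$ and $q=3$ this settles a
question recorded by Frantzikinakis, Host, and Kra, which was open
even for topological recurrence. More generally, we show that every
$\times p,\times q$-invariant probability measure on the circle,
when multiplied by $k!$, approaches the convex combinations of
Lebesgue measure and the point mass at zero along a set of $k$ of
density one. No entropy assumption is made. The main step confines the failure of
equidistribution of all $\times p,\times q$-orbits to a single family
of subexponentially many short arcs.
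\end{abstract}
\maketitle

\section{Introduction}
A subset $R$ of $\N=\{1,2,\ldots\}$ is called a set of measurable
recurrence when no invertible probability-preserving system
$(X,\cB,\mu,T)$ contains a set $A$ of positive measure with
$\mu(A\cap T^{-r}A)=0$ for all $r\in R$. Topological recurrence is
defined in the same way with nonempty open subsets of minimal systems,
and Bohr recurrence with rotations of tori. Each property implies the
next, and all three force $R$ to contain a multiple of every positive
integer.

The semigroup $\{2^m3^n:m,n\geq1\}$ fails this last test. Answering a
question of Bergelson~\cite[Question~3]{Bergelson}, Liu~\cite{Liu}
recently showed that this semigroup, like every finitely generated
one, is non-recurrent even for a weakly mixing system. Thus excluding
rotation factors does not restore recurrence. The other natural remedy
is to supply the missing multiples, which leads to the set
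\[
 \{k!\,2^m3^n:k,m,n\geq1\}.
\]

Frantzikinakis, Host, and Kra~\cite[Section~1.2]{FHK} describe the
topological recurrence of this set as a well-known open question.
Using Furstenberg's theorem on closed invariant sets~\cite{Furstenberg},
they proved that it is Bohr recurrent \cite[Theorem~1]{FHK}, and they
deduced recurrence for nilsystems and for a class of skew products.
We answer the question affirmatively, in the stronger measurable form
and with the optimal lower bound. Recall that $R$ is a van der Corput
set if a real sequence $(u_n)$ is equidistributed modulo one whenever
all the sequences $(u_{n+r}-u_n)$, $r\in R$, are.

\begin{theorem}\label{thm:main}
Let $p$ and $q$ be distinct primes and put
\[
 R=\{k!\,p^mq^n:k,m,n\geq1\}.
\]
For every invertible probability-preserving system $(X,\cB,\mu,T)$,
every $A\in\cB$, and every $\varepsilon>0$, there is an $r\in R$ with
\[
 \mu(A\cap T^{-r}A)>\mu(A)^2-\varepsilon.
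\]
Moreover, $R$ is a van der Corput set.
\end{theorem}

In particular, the semigroup generated by any two or more primes
becomes recurrent after multiplication by the factorials. The index
$k$ may be restricted to any set of positive upper density;
see Corollary~\ref{cor:combinatorial}.

Write $\T=\R/\Z$, let $\|x\|$ be the distance from $x$ to $0$ in $\T$,
and let $\lambda$ be Lebesgue measure. The primes $p,q$ are fixed
throughout. A measure on $\T$ is called \emph{invariant} if
multiplication by $p$ and multiplication by $q$ both preserve it.
Theorem~\ref{thm:main} would follow by averaging from Furstenberg's
conjecture that $\lambda$ is the only nonatomic invariant probability
measure. That conjecture is open, and we use the following
unconditional substitute.

\begin{theorem}\label{thm:factorials}
Let $\nu$ be an invariant probability measure, and let $\nu_k$ be its
image under $x\mapsto k!\,x$. There is a set of integers $k$ of density
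one along which every weak-$*$ limit point of $\nu_k$ is a convex
combination of $\lambda$ and $\delta_0$.
\end{theorem}

Both results rest on a theorem in which factorials do not appear.
Put
\[
 \Gamma_B=\{p^mq^n:0\leq m,n<B\}\qquad(B\in\N).
\]

\begin{theorem}\label{thm:general}
For every $\varepsilon>0$ there are sets $\cE_L\subset\T$, $L\in\N$,
each a union of at most $2^{\varepsilon L}$ closed arcs of radius
$2^{-L}$, with the following property. For every closed set
$C\subset\T$ and every $\delta>0$ there is an $A_0$ such that
\begin{equation}\label{eq:orbits}
 \#\{\gamma\in\Gamma_B:\gamma x\in C\setminus\cE_L\}
 \leq(\lambda(C)+\delta)B^2
\end{equation}
whenever $x\in\T$, $L\geq A_0$, and $B\geq A_0L$. Consequently,
\begin{equation}\label{eq:measures}
 \nu(C\setminus\cE_L)\leq\lambda(C)+\delta\qquad(L\geq A_0)
\end{equation}
for every invariant probability measure $\nu$.
\end{theorem}

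Rudolph~\cite{Rudolph} proved Furstenberg's conjecture for ergodic
measures of positive entropy; see also Johnson~\cite{Johnson}. For one
fixed $\nu$, his theorem gives \eqref{eq:measures} once $L$ is large in
terms of $\nu$. The content of Theorem~\ref{thm:general} is that
neither $\cE_L$ nor $A_0$ depends on $\nu$. We need this because
$\nu_k$ changes with $k$ and must be examined at a scale $L$
comparable to $\log k$. The effective form of Rudolph's theorem due to
Bourgain, Lindenstrauss, Michel, and Venkatesh~\cite{BLMV}, extended by
Burton and Juschenko~\cite{BJ}, bounds a measure from below by a
multiple of $\lambda$ determined by its entropy at a finite scale. It
does not locate the remaining mass. In zero entropy,
Hochman~\cite{Hochman} has recently obtained density of orbits, which
does not control Fourier coefficients.

Theorem~\ref{thm:factorials} comes from the identity
$(k+h)!=(k+1)\cdots(k+h)\,k!$, which Garaev, Luca, and
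Shparlinski~\cite{GLS} used to study factorials modulo a prime. If
$k!\,x$ and $(k+h)!\,x$ both lie in $\cE_L$, then the two arcs
containing them leave few possibilities for $k$, unless $k!\,x$ is
very close to a rational with small denominator. Since there are few
pairs of arcs, for most $k$ only the second alternative can occur. Another application of
Theorem~\ref{thm:general}, at the scale of the denominator, reduces
it to bounded denominators, and these are cleared after a bounded
number of further steps. Hence the sequence $k!\,x$ rarely visits
$\cE_L$ away from $0$.

For Theorem~\ref{thm:general}, we take $\cE_L$ to be the set of points
that can be described to precision $2^{-L}$ with at most
$\varepsilon L$ bits. Rudolph's theorem shows that the non-Lebesgue part
of an orbit consists of points that are highly compressible at a much
smaller scale $\ell$. We must prove that these points remain
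compressible at scale $L$.

Arrange the orbit $p^mq^nx$ in the plane, at the positions
$(m\log p,n\log q)$. Knowing one point to high precision amounts to
knowing the orbit on a triangle. The Subspace Theorem shows that a
side of a known triangle can be pushed outwards by a distance $D$, once
we are given some small triangles along the new side whose sizes add
up to slightly more than $D$. This applies only when the ratio of the
scales is bounded, and each application has a loss, whereas $L/\ell$
is unbounded. We therefore use a stopping-time argument, modelled on
the rising sun lemma and the Calder\'on--Zygmund decomposition.

Suppose that the description rate is nearly constant on a square.
Remove the subsquares, of all sizes, on which it is nearly constant
and larger by at least $\kappa$. The remaining compressible points can
occupy only a proportion $O(\kappa)$ of the columns, since otherwise
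they would give a description of the square below its rate. The same
holds for rows, so these points have relative area $O(\kappa^2)$. The
rate is bounded, so the procedure stops after $O(1/\kappa)$
generations, and the total area is $O(\kappa)$. A density point
argument and a second use of the Subspace Theorem then lead to
scale $L$ itself.

The method is ineffective. It does not decide Furstenberg's conjecture,
and it does not address multiple recurrence along $R$, about which
\cite{FHK} also asks.

\smallskip

\noindent\textbf{Organization of the paper.}
Section~\ref{sec:preliminaries} states the results we quote and derives
two Diophantine lemmas. Section~\ref{sec:scales} compares complexity
at different scales and proves Theorem~\ref{thm:general}.
Section~\ref{sec:applications} deduces Theorems~\ref{thm:factorials}
and~\ref{thm:main}.

\section{Preliminaries and Diophantine estimates}\label{sec:preliminaries}

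\subsection{Notation and invariant measures}
Logarithms are to base $2$, and implied constants may depend on $p,q$.
We write $|E|$ for length or area, $\ee{t}=\exp(2\pi it)$, and
$\widehat\sigma(n)=\int\ee{nt}\,d\sigma(t)$. For real $a,b\geq0$, put
\[
 m(a)=\lceil a/\log p\rceil,\qquad n(b)=\lceil b/\log q\rceil,\qquad
 \gamma(a,b)=p^{m(a)}q^{n(b)}.
\]

Rudolph's theorem~\cite{Rudolph} states that an invariant probability
measure which is ergodic for the joint action either equals $\lambda$
or has zero entropy under multiplication by $p$. By the ergodic
decomposition, every finite invariant measure has the form
\begin{equation}\label{eq:rudolph}
 c\lambda+c'\rho,\qquad c,c'\geq0,
\end{equation}
where $\rho$ is an invariant probability measure with zero entropy
under multiplication by $p$.

\subsection{Two consequences of the Subspace Theorem}
In this subsection $v$ ranges over $\{\infty,p,q\}$, with the usual
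absolute values $|\cdot|_v$. We use the theorem of Schmidt and
Schlickewei in the following form \cite[Corollary~7.2.5]{BG}.
Let $k\geq2$ and $\varepsilon>0$. For each $v$, let
$L_{v,1},\ldots,L_{v,k}$ be linearly independent rational linear forms
in $k$ variables. Then the nonzero $\mathbf x\in\Z[1/pq]^k$ with
\[
 \prod_v\prod_{j=1}^k|L_{v,j}(\mathbf x)|_v
 <\Bigl(\prod_v\max_j|x_j|_v\Bigr)^{-\varepsilon}
\]
lie in finitely many proper subspaces of $\Q^k$.

It is convenient to pass to a limit. Fix real numbers $t_i\to\infty$
and a nonprincipal ultrafilter $\omega$ on $\N$. Let $\mathcal V$ be the
$\Q$-vector space of rational sequences $d=(d_i)$, where two sequences
are identified if they agree $\omega$-almost everywhere. Put
\[
 \deg_vd=\lim_\omega t_i^{-1}\log|d_i|_v,
\]
and define $\deg_\infty$ in the same way for real sequences. Degrees
are unchanged by nonzero constant factors, and
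$\deg_v(d+d')\leq\max(\deg_vd,\deg_vd')$. Hence sequences with distinct
finite $v$-degrees are linearly independent over $\Q$. Call $d$
\emph{admissible} if its terms lie in $\Z[1/pq]$ and
$\deg_vd<+\infty$ for each $v$.

\begin{lemma}\label{lem:degrees}
Let $V\subset\mathcal V$ be spanned by finitely many admissible
elements, and let $\cB_v$ be a basis of $V$ for each $v$. Then
\[
 \sum_v\sum_{d\in\cB_v}\deg_vd\geq0.
\]
\end{lemma}

\begin{proof}
Choose a basis $\mathbf x=(x_1,\ldots,x_k)$ of admissible elements.
The case $k=0$ is trivial, and the case $k=1$ is the product formula.
Let $k\geq2$. The members of $\cB_v$ are the values at $\mathbf x$ of
$k$ independent rational linear forms. If the sum were negative, the
product of these forms at the $i$th term of $\mathbf x$ would be at
most $2^{-ct_i}$ for some $c>0$ and $\omega$-almost every $i$. The
product of maxima in the Subspace Theorem is $2^{O(t_i)}$. Thus
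$\omega$-almost every term would lie in one fixed proper subspace,
contrary to the independence of $x_1,\ldots,x_k$.
\end{proof}

The first consequence concerns a fraction whose denominator is a power
of $p$. It is essential later that the constant $1+\kappa$ can be
arbitrarily close to $1$.

\begin{lemma}\label{lem:returns}
Let $C_0\geq1$ and $\kappa>0$, and let $D$ be sufficiently large.
Suppose that $\xi\in p^{-k}\Z$ with $p^k\leq2^D$. Suppose that
$l\leq C_0$, that $0\leq n_1<\cdots<n_l\leq n_1+C_0D$ are integers, and
that $w_1,\ldots,w_l\geq0$ satisfy
\[
 w_j\leq(n_{j+1}-n_j)\log q\quad(j<l),\qquad
 \sum_{j=1}^lw_j\geq(1+\kappa)D.
\]
If $\|q^{n_j}\xi\|\leq2^{-w_j}$ for every $j$, then $\xi\in\Z$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $l$ fixed and $D\to\infty$, and
use the values of $D$ as the sequence $(t_i)$. Replacing $\xi$ by
$q^{n_1}\xi$, we may assume that $n_1=0$. Let $z_j$ be an integer
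nearest to $q^{n_j}\xi$, and put $d_j=\xi-z_jq^{-n_j}$. Since
$q^{n_j}\xi\notin\Z$, we have $d_j\ne0$ and $w_j\leq D$. Let $b_j$ and
$u_j$ be the $\omega$-limits of $n_j\log q/D$ and $w_j/D$. Then
\[
 \deg_\infty d_j\leq-b_j-u_j,\quad \deg_qd_j\leq b_j,\quad
 \deg_pd_j\leq1,\quad\deg_p(d_j-d_{j'})\leq0.
\]
The numbers $\beta_j=\deg_qd_j$ are finite by the product formula.

Partition the indices into classes according to the value of
$\beta_j$, and let $I$ consist of the last index of each class.
If a class has first index $j'$ and last index $j$, then
\[
 b_j+u_j-\beta_j\geq b_j+u_j-b_{j'}\geq u_{j'}+u_{j'+1}+\cdots+u_j.
\]
The elements $d_j$, $j\in I$, have distinct $q$-degrees, so they form
a basis of their span. Use this basis at $\infty$ and at $q$. At $p$,
keep one of its elements and subtract it from the others.
Lemma~\ref{lem:degrees} gives
\[
 0\leq1+\sum_{j\in I}(\beta_j-b_j-u_j)
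 \leq1-\sum_{j=1}^lu_j\leq-\kappa,
\]
a contradiction.
\end{proof}

The second consequence concerns an arbitrary point of $\T$. It is
related to the bound for $\gcd(p^n-1,q^n-1)$ of Bugeaud, Corvaja, and
Zannier~\cite{BCZ}. The use of bases adapted to a filtration at each
place is in the spirit of Faltings and W\"ustholz~\cite{FW}.

\begin{lemma}\label{lem:grid}
For every $R\in\N$ and $\theta>0$ there is an $N$ such that, for all
sufficiently large $w$ and all $y\in\T$,
\[
 \#\bigl\{(i,j)\in\{0,\ldots,N-1\}^2:
 2^{-Rw}<\|\gamma(iw,jw)y\|\leq2^{-w}\bigr\}\leq\theta N^2.
\]
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for some $N$. We show that $N$ is
bounded in terms of $R$ and $\theta$. Take counterexamples with
$w\to\infty$ for which the displayed set is a fixed set $\cC$, and
define degrees using the values of $w$. Represent $y$ in $[0,1)$. For
$z=(i,j)\in\cC$, let $r_z$ be a point of $\gamma(iw,jw)^{-1}\Z$ nearest
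to $y$. Then $r_z$ is admissible, and
\[
 \deg_pr_z\leq i,\qquad\deg_qr_z\leq j,\qquad
 -i-j-R\leq\deg_\infty(r_z-y)\leq-i-j-1.
\]
For $W\subset\Z^2$, let $\rk W$ be the dimension of the span of the
vectors $(1,r_z)\in\Q\times\mathcal V$, $z\in W\cap\cC$. Points of
$\cC$ in one row at mutual distances at least $R$ give distinct values
of $\deg_\infty(r_z-y)$, so their vectors are independent. Hence
\begin{equation}\label{eq:row-rank}
 \rk W\geq R^{-1}\max_j\#\{i:(i,j)\in W\cap\cC\}.
\end{equation}

By a window of size $D$ we mean a set
$W=\{(i,j)\in\Z^2:u_p,u_q,u_\infty\geq0\}$, where
\[
 u_p=i_1-i,\qquad u_q=j_1-j,\qquad u_\infty=D-u_p-u_q
\]
for some integers $i_1,j_1$. If $z,z'\in W\cap\cC$ and
$u_v(z)\leq u_v(z')$, then
\[
 \deg_v(r_z-r_{z'})\leq c_v-u_v(z),
\]
where $c_p=i_1$, $c_q=j_1$, and $c_\infty=D-1-i_1-j_1$.

Suppose that $k=\rk W\geq1$. For each $v$, let $I_v\subset W\cap\cC$
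index $k$ independent vectors, and let $z_v$ maximize $u_v$ on $I_v$.
The elements $r_z-r_{z_v}$, $z\in I_v\setminus\{z_v\}$, form a basis of
the span of all differences $r_z-r_{z'}$ with $z,z'\in W\cap\cC$.
Since $u_v(z_v)\leq D$, Lemma~\ref{lem:degrees} gives
\[
 \sum_v\sum_{z\in I_v}u_v(z)\leq(k-1)(D-1)+3D.
\]
If the three sets $I_v$ are equal, the left side is $kD$, so
$k\leq2D+1$. If instead each $I_v$ is chosen greedily in decreasing
order of $u_v$, we obtain
\begin{equation}\label{eq:greedy}
 \sum_v\sum_{t=1}^D\rk(W\cap\{u_v\geq t\})\leq D\rk W+2D.
\end{equation}
Note that $W\cap\{u_v\geq t\}$ is a window of size $D-t$.

Let $\rho(D)=N^{-2}\sum_W\rk W$, where the sum is over all windows of
size $D$, and put $G(D)=\sum_{0\leq d<D}\rho(d)$. Let $D\leq N$. At
most $4N^2$ windows of size $D$ meet $\cC$. Each has $D+1$ rows, and
each point lies in $(D+1)(D+2)/2$ of them. By \eqref{eq:row-rank} and
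the bound on $k$,
\[
 \frac{\theta(D+1)}{2R}\leq\rho(D)\leq4(2D+1),\qquad
 \frac{\theta D(D+1)}{4R}\leq G(D)\leq4D^2.
\]
Summing \eqref{eq:greedy} gives $3G(D)\leq D\rho(D)+8D$. For
$g(D)=G(D)/(D(D+1)(D+2))$, this reads
\[
 g(D+1)\geq g(D)-\frac8{(D+1)(D+2)(D+3)}.
\]
Put $D_0=\lceil16R/\theta\rceil$. If $N\geq D_0$, then
\[
 \frac4N\geq g(N)\geq
 \frac{\theta}{4R(D_0+2)}-\frac4{(D_0+1)(D_0+2)}>0.
\]
This bounds $N$.
\end{proof}

\subsection{Description length}
Let $K(o)$ be the prefix Kolmogorov complexity of a finite object $o$,
such as an integer or a rational point of $\T$. We use three standard
facts~\cite{LV}. At most $2^u$ objects satisfy $K(o)\leq u$. An integer
of absolute value at most $2^s$ has complexity at most
$s+O(\log(s+2))$. If a fixed algorithm produces $o$ from a list
$o_1,\ldots,o_l$, then
\[
 K(o)\leq K(o_1)+\cdots+K(o_l)+O(\log(l+1)).
\]
Following Lutz and Mayordomo~\cite{LM}, put
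\[
 K(y,s)=\min\{K(r):r\in\Q/\Z,\ \|y-r\|\leq2^{-s}\}
 \qquad(y\in\T,\ s\geq0).
\]
Given $x\in\T$, define
\[
 F(a,b,s)=K(\gamma(a,b)x,s)\qquad(a,b,s\geq0).
\]
We identify $(a,b,s)$ with the triangle with vertices $(a,b)$,
$(a+s,b)$, $(a,b+s)$, and we also write it as $(z,s)$ with $z=(a,b)$.
A rational attaining the minimum is called a \emph{name} of the
triangle. All estimates for $F$ below are uniform in $x$.

\begin{lemma}\label{lem:basic}
The following hold up to additive errors $O(\log(s+t+2))$, where $t=0$
in \textup{(a)} and \textup{(b)}.
\begin{enumerate}
\item[(a)] $0\leq F(a,b,s)\leq s$.
\item[(b)] $F(a',b',s')\leq F(a,b,s)$ if the first triangle lies in the
second.
\item[(c)] Changing each of $a,b,s$ by at most $t$ changes $F(a,b,s)$
by at most $3t$.
\item[(d)] $F(a,b,s+t)$ is at most each of the three sums
\[
\begin{gathered}
 F(a,b,s)+F(a+s,b,t),\qquad F(a,b,s)+F(a,b+s,t),\\
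 F(a+s,b,t)+F(a,b+t,s).
\end{gathered}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The precision of an approximation can be improved by $t$ bits at a
cost of $t+O(\log(s+t+2))$ bits. Multiplication by $p^mq^n$ loses
$\log(p^mq^n)$ bits of precision, and it can be undone by specifying
one of $p^mq^n$ preimages. This proves (a)--(c).

For (d), we show that the two names confine $y=\gamma(a,b)x$ to $O(1)$
arcs of radius $2^{-s-t}$. These arcs can be listed, and the correct
one is specified with $O(1)$ bits. In the first sum, we know $y$ to
precision $2^{-s}$ and $Py$ to precision $2^{-t}$, where $P\asymp2^s$
is a power of $p$, and the assertion is clear. The second sum is
symmetric. In the third, we know $Py$ to precision $2^{-t}$ and $Qy$ to
precision $2^{-s}$, where $Q\asymp2^t$ is a power of $q$. The
difference of two possible values of $y$ is within $O(2^{-s-t})$ of
both some $j/P$ and some $j'/Q$. Hence $jQ$ is congruent modulo $P$ to
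a bounded integer. As $P$ and $Q$ are coprime, this leaves $O(1)$
choices of $j$ modulo $P$.
\end{proof}

Let $\cL$ be the set of functions on $[0,\infty)^3$ that satisfy
(a)--(d) without error terms. It is compact for locally uniform
convergence. By Lemma~\ref{lem:basic} and the Arzel\`a--Ascoli
argument, every sequence of functions
\[
 (z,s)\longmapsto S^{-1}F(z_0+Sz,Ss),\qquad S\to\infty,
\]
where $x$ and $z_0$ may vary, has a subsequence converging locally
uniformly to a member of $\cL$.

The next lemma is a simple case of Brudno's comparison between entropy
and complexity~\cite{Brudno}.

\begin{lemma}\label{lem:zero-entropy}
Let $\rho$ be an invariant probability measure with zero entropy under
multiplication by $p$. For every $A\geq1$ there are $\ell\geq A$ and an
open set $O$ with $\rho(O)\geq1/2$ on which $K(y,\ell)\leq\ell/A$.
\end{lemma}

\begin{proof}
Put $\tau=1/(6A)$. For large $n$, the first $n$ digits in base $p$ have
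entropy at most $\tau n-1$, so they admit a prefix code of mean length
at most $\tau n$. Fix this code and apply it to $N$ consecutive blocks.
By invariance,
\[
 \int K(y,Nn)\,d\rho(y)\leq\tau Nn+O(\log N).
\]
For large $N$, Markov's inequality gives $K(y,Nn)\leq3\tau Nn$ on a set
of measure at least $1/2$. Let $O$ be the open
$2^{-Nn}$-neighbourhood of this set, and take $\ell=Nn-1$.
\end{proof}

\section{Complexity and exceptional sets}\label{sec:scales}
We first show that a square on which $F$ grows at a positive rate
contains few points that are compressible at a smaller scale. We then
pass to the largest scale and prove Theorem~\ref{thm:general}.

\subsection{Extending triangles and finding regular squares}
Lemma~\ref{lem:returns} has the following interpretation.

\begin{lemma}\label{lem:decode}
Let $C_0\geq1$ and $\kappa>0$, and let $D$ be sufficiently large.
Let $0\leq a^*<a\leq a^*+D$ and $b_0\geq0$. Let $[b_j,b_j+w_j)$,
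$1\leq j\leq l\leq C_0$, be disjoint subintervals of an interval of
length $C_0D$, with
\[
 b_j\geq b_0,\qquad w_j\geq D/C_0,\qquad\sum_jw_j\geq(1+\kappa)D.
\]
Let $r$ be a rational within $2^{-s}$ of $\gamma(a,b_0)x$, where
$s\geq b_j+w_j-b_0+\log q$ for all $j\geq1$. Put $k=m(a)-m(a^*)$, and
let $r^*$ be the solution of $p^kr^*=r$ within $2^{-s}p^{-k}$ of
$\gamma(a^*,b_0)x$. Then a fixed algorithm computes $r^*$ from $r$, the
integers $k$, $\lfloor w_j\rfloor$, $n(b_j)-n(b_0)$, and names of the
triangles $(a^*,b_j,w_j)$.
\end{lemma}

\begin{proof}
Order the intervals increasingly. Write $n_j=n(b_j)-n(b_0)$, and let
$r_j$ be the given names. Since $q^{n_j}2^{-s}\leq2^{-w_j}$,
\[
 \|q^{n_j}r^*-r_j\|\leq2^{1-\lfloor w_j\rfloor}\qquad(1\leq j\leq l).
\]
The algorithm tests these inequalities on all $p^k$ preimages of $r$.
Two preimages that pass differ by some $\xi\in p^{-k}\Z$ with
$\|q^{n_j}\xi\|\leq2^{3-w_j}$. Apply Lemma~\ref{lem:returns} with
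$D+\log p$, $w_j-3-\log q$, $2C_0$, and $\kappa/2$ in place of $D$,
$w_j$, $C_0$, and $\kappa$. It gives $\xi\in\Z$, so only $r^*$ passes.
\end{proof}

All squares and rectangles are half-open, have sides parallel to the
axes, and lie in $[0,\infty)^2$. Dyadic subsquares are obtained by
repeated bisection. A square $Q$ of side $S$ is \emph{$A$-regular with
slope $\alpha$} if
\[
 |F(z,s)-\alpha s|\leq S/A\qquad(z\in\overline Q,\ 0\leq s\leq3S).
\]
When $A$ and $S$ are large, Lemma~\ref{lem:basic}(a) gives
$\alpha\leq2$.

\begin{lemma}\label{lem:regular}
For every $A\geq1$ there is a $J$ with the following property. For
every square of side $S\geq J$ there is a $j\leq J$ such that a
proportion at least $1-1/A$ of its dyadic subsquares of side $2^{-j}S$
are $A$-regular.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $J\to\infty$, rescale each square
to $[0,1)^2$, and pass to a limit $\Phi\in\cL$. Put
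$H(s)=\int_{[0,1]^2}\Phi(z,s)\,dz$. Translating the domain by $O(t)$
changes this integral by $O(st)$. By (b) and (d),
\[
 H(t)\leq\lceil t/s\rceil H(s)+O(t^2)\qquad(0<s\leq t\leq1).
\]
Letting $s\to0$ and then $t\to0$ shows that $H(s)/s$ converges as
$s\to0$.

For a member of $\cL$, call the difference of the two sides of an
inequality in (d) a defect. Defects are continuous and nonnegative.
Choose a dyadic subsquare of $[0,1)^2$ of side $\sigma=2^{-j}$ uniformly
at random, let $z_0$ be its lower left corner, and put
\[
 \Psi(z,s)=\sigma^{-1}\Phi(z_0+\sigma z,\sigma s).
\]
Then $\Psi\in\cL$. For fixed $s,t$, the expected integral of a defect
of $\Psi$ over a fixed unit square is
\[
 \sigma^{-1}\bigl(H(\sigma s)+H(\sigma t)-H(\sigma s+\sigma t)\bigr)
 +O(\sigma),
\]
which tends to $0$. Thus every limit of the laws of $\Psi$ is carried
by functions with equality in all three parts of (d). For such a
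function, comparison of the first and third sums shows that it is
independent of $b$. Comparison of the first and second then shows that
it is independent of $a$. Being additive in $s$, it equals $\alpha s$
for some $\alpha$.

Hence, for some $j$, the function $\Psi$ is within $1/(2A)$ of a
function $\alpha s$ on $[0,1]^2\times[0,3]$ with probability at least
$1-1/A$. This $j$ works for all sufficiently late counterexamples in
the chosen subsequence, a contradiction.
\end{proof}

\subsection{A stopping-time argument}
Put
\[
 Z(\ell,A)=\{z\in[0,\infty)^2:F(z,\ell)\leq\ell/A\}.
\]
The next lemma is one step of the argument. Its error is quadratic in
the gain of slope.

\begin{lemma}\label{lem:generation}
Let $0<h<1$, $0<\kappa<1/10$, and $A'\geq1$. There is an $A\geq A'$
with the following property. Let $\ell\geq A$, and let $Q$ be an
$A$-regular square with slope $\alpha\geq h$ and side $S\geq A\ell$.
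Let $U$ be the union of the dyadic subsquares of $Q$ that have side at
least $A'\ell$ and are $A'$-regular with slope at least
$\alpha+\kappa$. Then
\[
 |(Z(\ell,A)\cap Q)\setminus U|\leq5000(\kappa/h)^2|Q|.
\]
\end{lemma}

\begin{proof}
Put $\eta=\kappa^2$. Increasing $A'$ shrinks $U$, so we may assume that
$A'\geq2/\eta$. Fix a power of two $\Lambda\geq16\kappa^{-3}$. We choose
$A_1$ large in terms of $\kappa$ and $A'$, and then $A$ large in terms
of all these numbers. Implied constants may depend on $\kappa,A',A_1$,
but not on $A$. Write
\[
 Q=[a_0,a_0+S)\times[b_0,b_0+S),\qquad E=(Z(\ell,A)\cap Q)\setminus U.
\]

Call a product of dyadic subintervals of the sides of $Q$ \emph{tall}
if its height is $\Lambda$ times its width. Any two tall rectangles are
nested or disjoint. Let $E_p$ consist of the points $z\in E$ such that
$|E\cap\Pi|\geq\eta|\Pi|$ for every tall rectangle $\Pi\ni z$.
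Considering the maximal rectangles for which this inequality fails, we
get $|E\setminus E_p|\leq\eta|Q|$. Let $X_p$ be the set of $a$ for
which the vertical section of $E_p$ at $a$ has length at least
$\eta S$. We claim that
\begin{equation}\label{eq:columns}
 |X_p|\leq65\kappa S/h.
\end{equation}
The part of $E$ with first coordinate outside $X_p$ has area at most
$2\eta|Q|$. Interchanging $p$ and $q$ gives a set $X_q$ of second
coordinates with the same properties. Therefore
\[
 |E|\leq4\eta|Q|+|X_p|\,|X_q|\leq5000(\kappa/h)^2|Q|,
\]
and it remains to prove \eqref{eq:columns}.

Choose $\lceil1/\eta\rceil$ horizontal lines through $Q$ independently
and uniformly. For each $a\in X_p$, one of them meets $E_p$ above $a$
with probability at least $1/2$. Fix the lines so that this happens on
a subset of $X_p$ of length at least $|X_p|/2$. In the part of this
subset lying in $[a_0,a_0+S-\ell]$, take a maximal $\ell$-separated set
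$a_1>\cdots>a_N$. Then
\begin{equation}\label{eq:checkpoints}
 |X_p|\leq4N\ell+2\ell.
\end{equation}

We now describe $\gamma(a_0,b_0)x$. Begin with a name of
$(a_0+S,b_0,2S)$, which costs at most $2\alpha S+S/A$ bits. For each
chosen line, at height $b$, record $n(b)-n(b_0)$; this costs
$O(\log S)$ bits in all. For $a_0\leq a\leq a_0+S$, put
$k=m(a_0+S)-m(a)$, and let $r(a)$ be the preimage of the name under
multiplication by $p^k$ that is within $2^{-2S}p^{-k}$ of
$\gamma(a,b_0)x$. We compute $r(a_1),\ldots,r(a_N),r(a_0)$ in turn.
Consider one step, from $a$ to $a'=a-D$.

Suppose first that $D>S/\Lambda$, or that this is the last step.
A name of $(a',b_0,D)$ leaves $O(1)$ possibilities for $r(a')$. The step
therefore costs at most $\alpha D+S/A+O(\log S)$ bits. There are at
most $\Lambda+1$ steps of this kind.

In every other step, $\ell\leq D\leq S/\Lambda$ and $(a',b)\in E_p$ for
one of the chosen heights $b$. We show that such a step costs at most
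\begin{equation}\label{eq:step-cost}
 (\alpha+14\kappa)D-\alpha\ell
\end{equation}
bits. Let $\Pi$ be the tall rectangle containing $(a',b)$ whose width
$\sigma$ lies in $(\kappa D/2,\kappa D]$. The set $E$ fills a proportion
at least $\eta$ of $\Pi$, and $\eta\Lambda\sigma\geq8D$. We choose
triangles $(a^*,b_j,w_j)$ on one vertical line through $\Pi$, as
follows.

\smallskip
\emph{Case 1: $D>A_1\ell$.}
Split $\Pi$ into $\Lambda$ squares, and apply Lemma~\ref{lem:regular}
with parameter $A'$ to each. If $A_1$ is large, the lemma applies and
the resulting subsquares have side at least
$2^{-J}\sigma\geq A'\ell$. The regular ones that meet $E$ fill a
proportion at least $\eta-1/A'\geq\eta/2$ of $\Pi$. They are not
contained in $U$, so their slopes are less than $\alpha+\kappa$. Some
vertical line, with first coordinate $a^*$, meets them in total length
at least $4D$. Each has side at most $\kappa D$. We can thus select some
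of the intervals of intersection, say $[b_j,b_j+w_j)$, with
\[
 (1+3\kappa)D\leq\sum_jw_j\leq(1+4\kappa)D.
\]
By regularity, $F(a^*,b_j,w_j)\leq(\alpha+2\kappa)w_j$. As
$\alpha\leq2$, names of these triangles cost at most
$(\alpha+11\kappa)D$ bits.

\smallskip
\emph{Case 2: $D\leq A_1\ell$.}
Some vertical line, with first coordinate $a^*$, meets $E\cap\Pi$ in
length at least $8D$. Choose $\lceil2D/\ell\rceil$ points $(a^*,b_j)$ of
$E\cap\Pi$ at mutual distances at least $\ell$, and put $w_j=\ell$. Since
$E\subset Z(\ell,A)$, names of these triangles cost at most
$3D/A\leq\kappa D$ bits.

\smallskip
In both cases $|a^*-a'|\leq\kappa D$. There are $O(1)$ intervals, each
of length at least a constant multiple of $D$. They lie within $O(D)$
of $b$, and their total length is at least $(1+\kappa)^2D$. Since
$D\geq A$, Lemma~\ref{lem:decode} applies with $(1+\kappa)D$ in place
of $D$ and with $s=2S$. It yields $r(a^*)$. The auxiliary integers cost
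only $O(\log D)$ bits, because we may specify which chosen line has
height $b$ and then give the differences $n(b_j)-n(b)$. We obtain
$r(a')$ from $r(a^*)$ by multiplying by a power of $p$ or by specifying
a preimage, at a cost of at most $\kappa D+O(\log D)$ bits. For large
$A$, the logarithmic terms total at most $\kappa D$.

The step thus costs at most $(\alpha+13\kappa)D$ bits in Case~1, where
$\alpha\ell\leq2D/A_1\leq\kappa D$. It costs at most $3\kappa D$ bits in
Case~2, where $\alpha\ell\leq\alpha D$. This proves
\eqref{eq:step-cost}.

The values of $D$ add up to $S$, and $r(a_0)$ is within $p2^{-3S}$ of
$\gamma(a_0,b_0)x$. Adding all the costs and using the regularity of
$Q$, we find
\[
\begin{aligned}
 3\alpha S-S/A-O(1)&\leq F(a_0,b_0,3S-\log p)\\
 &\leq(3\alpha+14\kappa)S-N\alpha\ell+O(S/A+\log S).
\end{aligned}
\]
For large $A$ this gives $N\alpha\ell\leq16\kappa S$. Now
\eqref{eq:columns} follows from \eqref{eq:checkpoints}.
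\end{proof}

\begin{proposition}\label{prop:slope}
Let $0<h<1$ and $\eta>0$, and let $A$ be sufficiently large. If
$\ell\geq A$ and $Q$ is an $A$-regular square with slope at least $h$
and side at least $A\ell$, then
\[
 |Z(\ell,A)\cap Q|\leq\eta|Q|.
\]
\end{proposition}

\begin{proof}
Choose $\kappa<1/10$ so that $G=\lceil2/\kappa\rceil$ satisfies
$5000G(\kappa/h)^2\leq\eta$. Choose $A^{(G)}$ so that an
$A^{(G)}$-regular square of side at least $A^{(G)}$ has slope at most
$2$. For $g=G,\ldots,1$, let $A^{(g-1)}$ be given by
Lemma~\ref{lem:generation} with $A'=A^{(g)}$. Let $A\geq A^{(0)}$.

Declare $Q$ to be of generation $0$. Apply the lemma to each square of
generation $g$, and let the maximal squares defining $U$ be of
generation $g+1$. The squares of generation $g$ are disjoint, have side
at least $A^{(g)}\ell$, and are $A^{(g)}$-regular with slope at least
$h+g\kappa$. Thus generation $G$ is empty. Since
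$Z(\ell,A)\subset Z(\ell,A^{(g)})$, the part of $Z(\ell,A)$ covered by
generation $g$ but not by generation $g+1$ has area at most
$5000(\kappa/h)^2|Q|$. Sum over $g<G$.
\end{proof}

\subsection{The largest scale}

\begin{proposition}\label{prop:transfer}
Let $x_i\in\T$ and $\ell_i\geq i$, and suppose that
$L_i/\ell_i\to\infty$ and $B_i/L_i\to\infty$. Put
\[
 \mu_i=\frac1{B_i^2}\sum_{\gamma\in\Gamma_{B_i}}\delta_{\gamma x_i},
 \qquad Z_i=\{y\in\T:K(y,\ell_i)\leq\ell_i/i\}.
\]
Then
\begin{equation}\label{eq:transfer}
 \frac1{L_i}\int_{Z_i}K(y,L_i)\,d\mu_i(y)\longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
For $y\in\T$, define
\[
 \Phi_{i,y}(z,s)=L_i^{-1}K(\gamma(L_iz)y,L_is),\qquad
 \beta_{i,y}(z)=1_{Z_i}(\gamma(L_iz)y).
\]
Call $(\Phi,\beta)$ a limit pair if, for some points $y_i$ and along a
subsequence, $\Phi_{i,y_i}\to\Phi$ locally uniformly and
$\beta_{i,y_i}\to\beta$ weak-$*$ in $L^\infty([0,\infty)^2)$. Then
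$\Phi\in\cL$ and $0\leq\beta\leq1$. In the first two steps we fix a
limit pair and such a subsequence.

\smallskip
\emph{Step 1. For almost every $z$ with $\beta(z)>0$, there is an $r>0$
with $\Phi(z,r)=0$.}

Let $z_0=(a_0,b_0)$ be a Lebesgue point of $\beta$ in the open quadrant,
with $\theta=\beta(z_0)>0$. Put $\psi(r)=\Phi(a_0-r,b_0,r)$, and fix an
integer $N\geq24/\theta$. For $D=r/(2N)$, the rectangle
\[
 \Pi=[a_0-r-2D,a_0-r-D)\times[b_0,b_0+r/2)
\]
consists of $N$ squares of side $D$. There is an $r_0>0$ such that the
mean of $\beta$ on $\Pi$ exceeds $\theta/2$ for every $r\leq r_0$.

Fix such an $r$, and let $0<h<1$. Choose $A\geq\max(1/h,6/\theta)$ large
enough for Proposition~\ref{prop:slope} with $\eta=\theta/6$. Take
$x=y_i$ with $i$ large. Then $Z(\ell_i,A)$ fills more than a proportion
$\theta/2$ of $L_i\Pi$. Apply Lemma~\ref{lem:regular} to each of the $N$
squares of $L_i\Pi$. The resulting subsquares have side at least
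$2^{-J}DL_i\geq A\ell_i$. The irregular ones fill a proportion at most
$\theta/6$. In a regular one with slope at least $h$, the set
$Z(\ell_i,A)$ fills a proportion at most $\theta/6$. Hence the regular
ones with slope less than $h$ fill a proportion at least $\theta/6$ of
$L_i\Pi$.

Some vertical line, with first coordinate $a^*$, meets these last
squares in total length at least $4DL_i$. Select intervals of
intersection $[b_j,b_j+w_j)$ of total length between $3DL_i$ and
$4DL_i$. They satisfy $F(a^*,b_j,w_j)\leq2hw_j$. Apply
Lemma~\ref{lem:decode}, with $2DL_i$ in place of $D$ and $\kappa=1/2$,
to a name of the triangle $L_i(a_0-r,b_0,r)$. Up to $O(1)$ bits of
precision, it describes a triangle containing $L_i(a_0-r-D,b_0,r+D)$.
Using Lemma~\ref{lem:basic} and letting $i\to\infty$, we obtain
\[
 \psi(r+D)\leq\psi(r)+8hD.
\]
As $h$ is arbitrary, $\psi(r+r/(2N))\leq\psi(r)$ for all $r\leq r_0$.
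Since $\psi(r)\to0$ as $r\to0$, it follows that $\psi(r_0)=0$.

Let $O$ be the union of the interiors of the triangles at which $\Phi$
vanishes. We have shown that $z_0$ is a vertex of such a triangle, so
$O$ has positive lower density at $z_0$. By the Lebesgue density
theorem, almost every point with $\beta>0$ belongs to $O$. Step~1 now
follows from property (b).

\smallskip
\emph{Step 2. Let $0<r<1$ and $Y_r=\{z:\Phi(z,2r)=0<\Phi(z,1)\}$.
For every $\theta>0$ there is an $N$, depending only on $r$ and
$\theta$, such that for every $z$ the set
\[
 \cC=\{u\in\{0,\ldots,N-1\}^2:z+ru\in Y_r\}
\]
has at most $\theta N^2$ elements.}

Take $N$ from Lemma~\ref{lem:grid} with $R=\lceil1/r\rceil$. Write
$y=\gamma(L_iz)y_i$, $w=rL_i$, and $\gamma_u=\gamma(wu)$. By
Lemma~\ref{lem:basic}(c),
\[
 L_i^{-1}K(\gamma_uy,L_is)\longrightarrow\Phi(z+ru,s).
\]
For $u\in\cC$ there is therefore a rational $r_u$ of complexity
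$o(L_i)$ within $2^{-2w}$ of $\gamma_uy$. In a fixed computable
enumeration, let $y'$ be the first rational such that
$\|\gamma_uy'-r_u\|\leq2^{-\lceil w\rceil-1}$ for all $u\in\cC$. It
exists, since every rational close enough to $y$ qualifies. Then
\[
 K(y')=o(L_i),\qquad\|\gamma_u(y-y')\|\leq2^{-w}\quad(u\in\cC).
\]
If $\#\cC>\theta N^2$, Lemma~\ref{lem:grid} gives some $u\in\cC$ with
$\|\gamma_u(y-y')\|\leq2^{-L_i}$. One value of $u$ occurs for infinitely
many $i$, and along these $i$ we have
$K(\gamma_uy,L_i)\leq K(\gamma_uy')=o(L_i)$. Thus $\Phi(z+ru,1)=0$,
contrary to $u\in\cC$.

\smallskip
\emph{Step 3. Averaging.}
Pass to a subsequence along which the left side of \eqref{eq:transfer}
converges. The law of $(\Phi_{i,y},\beta_{i,y})$ under $\mu_i$ has
finite support. The union of these supports and the set of limit pairs
is compact and metrizable. Along a further subsequence the laws
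therefore converge to a probability measure $\mathbb P$, which is
carried by the limit pairs.

Multiplication by $\gamma(L_iz)$ changes $\mu_i$ by $o(1)$ in total
variation, uniformly for bounded $z$, because $B_i/L_i\to\infty$.
Together with Lemma~\ref{lem:basic}(c), this shows that the law of
$\Phi$ under $\mathbb P$ is invariant under translations in $z$. Hence
$\mathbb P(z\in Y_r)$ does not depend on $z$, and it is $0$ by Step~2.
By Fubini's theorem, almost surely $Y_r$ has area zero for every
rational $r$. Step~1 then gives
\[
 \int_{[0,1]^2}\beta(z)\Phi(z,1)\,dz=0
 \qquad\mathbb P\text{-almost surely}.
\]
This integral is a bounded continuous function of the pair. By the
same total variation estimate, its mean under the $i$th law differs by
$o(1)$ from the left side of \eqref{eq:transfer}. The limit of the
latter is therefore $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
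Put
\[
 \cE_L=\{y\in\T:K(y,L)\leq\varepsilon L\}.
\]
This is a union of at most $2^{\varepsilon L}$ closed arcs of radius
$2^{-L}$. If \eqref{eq:orbits} fails for every $A_0$, there are $x_i$,
$L_i\to\infty$, and $B_i$ with $B_i/L_i\to\infty$, whose measures
$\mu_i$, defined as in Proposition~\ref{prop:transfer}, satisfy
$\mu_i(C\setminus\cE_{L_i})>\lambda(C)+\delta$. Let
\[
 f_i(y)=\min\Bigl\{1,\frac{K(y,L_i)}{\varepsilon L_i}\Bigr\}.
\]
By Lemma~\ref{lem:basic}(c), $f_i(py)-f_i(y)$ and $f_i(qy)-f_i(y)$ tend
to zero uniformly. So, along a subsequence, $f_i\mu_i$ converges to an
invariant measure, which we write as $c\lambda+c'\rho$ according to
\eqref{eq:rudolph}. Since $f_i=1$ outside $\cE_{L_i}$ and $C$ is closed,
the limit gives $C$ mass at least $\lambda(C)+\delta$. As $c\leq1$, we
must have $c'>0$.

For each $j$, Lemma~\ref{lem:zero-entropy} gives $\ell_j\geq j$ and an
open set $O_j$ with $\rho(O_j)\geq1/2$ on which
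$K(y,\ell_j)\leq\ell_j/j$. For all sufficiently large $i$, depending on
$j$, we have $L_i\geq j\ell_j$ and $\int_{O_j}f_i\,d\mu_i\geq c'/3$.
After passing to a subsequence and renumbering, both hold with $i=j$.
The left side of \eqref{eq:transfer} is then at least
$\varepsilon c'/3$ for every $i$, a contradiction.

This proves \eqref{eq:orbits}. Integrating it with respect to an
invariant measure gives \eqref{eq:measures}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Factorial multiples of invariant measures}
Put $P_h(k)=(k+1)\cdots(k+h)$, so that $(k+h)!=P_h(k)\,k!$. We need a
standard bound for polynomial congruences.

\begin{lemma}\label{lem:congruence}
Let $1\leq h\leq H$ and $c=H^{-2}$. For all $d,M\in\N$, at most
$H(Md^{-c}+1)$ integers $k\in(M,2M]$ have $P_h(k)$ in a given residue
class modulo $d$.
\end{lemma}

\begin{proof}
Suppose that $k_0<\cdots<k_h$ all satisfy $P_h(k_i)\equiv a\pmod d$.
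Since $P_h$ is monic, Lagrange interpolation gives
\[
 1=\sum_{i=0}^h\frac{P_h(k_i)-a}{\prod_{j\ne i}(k_i-k_j)}.
\]
Hence $d$ divides $\prod_{i<j}(k_j-k_i)$, and so $k_h-k_0\geq d^c$.
A half-open interval of length $d^c$ thus contains at most $h$
solutions.
\end{proof}

\begin{proposition}\label{prop:factorials}
Let $C\subset\T$ be closed with $0\notin C$. Then
\[
 \limsup_{M\to\infty}\ \sup_\nu\ \frac1M\sum_{M<k\leq2M}\nu_k(C)
 \leq2\lambda(C),
\]
where the supremum is over all invariant probability measures $\nu$.
\end{proposition}

\begin{proof}
Fix $0<\delta<1/2$, and put $H=\lceil1/\delta\rceil$ and $c=H^{-2}$.
For a rational $u\in\T$, let $d(u)$ be its denominator and put
$L(u)=\lceil3\log d(u)\rceil$.

\smallskip
\emph{Exceptional rationals.}
Apply Theorem~\ref{thm:general} with $\varepsilon=c/12$, $C$, and
$\delta$, obtaining sets $\cE'_L$ and a constant $A_0\geq1$. Put
$D_0=2^{A_0+3}$. Call $u$ \emph{exceptional} if $d(u)\leq D_0$, or if
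$u$ is within $2^{-L(u)}$ of $\cE'_{L(u)}$. Distinct rationals with
$L(u)=L$ are at least $2^{-2L/3}$ apart, so for $L>6$ each arc of
$\cE'_L$ accounts for at most one of them. There are therefore
$O(D^{c/4})$ exceptional rationals with denominator at most $D$.

Given $D_1$, discard every $k\in(M,2M]$ for which $P_h(k)u=u'$ for some
$1\leq h\leq H$ and some exceptional $u,u'$ with $D_1<d(u)\leq M$. The
equation forces $d(u')\leq d(u)$ and fixes $P_h(k)$ modulo $d(u)$. By
Lemma~\ref{lem:congruence}, the pairs with $D<d(u)\leq2D$ discard
$O(MD^{-c/2})$ integers. Summing over dyadic ranges, we can fix
$D_1\geq H$, independently of $M$, so that at most $\delta M$ integers
are discarded.

\smallskip
\emph{Points near rationals.}
From now on $M$ is large. Put
\[
 J=\lceil D_1/\delta\rceil,\qquad L=\lceil5J\log M\rceil,\qquad
 B=\lfloor\log M/\log(pq)\rfloor.
\]
Every member of $\Gamma_B$ is at most $M$. Fix $0<\tau<1$, independently
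of $M$, so that
\[
 B\geq A_0\lceil3\tau\log M\rceil,\qquad
 2\lceil\tau\log M\rceil\leq\delta B.
\]
Call $y\in\T$ \emph{major} if it is within $2^{-L/2}$ of a rational with
denominator at most $M^\tau$. This rational is unique; denote it by
$u(y)$. Let $C^*$ be the set of major $y\in C$ for which $u(y)$ is not
exceptional. We claim that
\begin{equation}\label{eq:major}
 \rho(C^*)\leq\lambda(C)+2\delta
\end{equation}
for every invariant probability measure $\rho$.

Fix $y$, and consider the $\gamma\in\Gamma_B$ for which $\gamma y$ is
major. Since $2M2^{-L/2}<M^{-2\tau}$, any two of them satisfy
\[
 \gamma'u(\gamma y)=\gamma u(\gamma'y),\qquad
 u(\gamma'y)=(\gamma'/\gamma)u(\gamma y)\quad\text{if }\gamma\mid\gamma'.
\]
By the first identity, all the denominators $d(u(\gamma y))$ have the
same largest divisor $d$ coprime to $pq$. By the second, for each fixed
exponent of $q$ in $\gamma$, at most $\lceil\tau\log M\rceil$ of these
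denominators are divisible by $p$. The same holds with $p$ and $q$
interchanged. Apart from at most $\delta B^2$ values of $\gamma$, the
denominator therefore equals $d$.

For the remaining values, $\gamma y\in C^*$ implies that $d>D_0$ and
$\gamma y\in C\setminus\cE'_{L'}$, where
$L'=\lceil3\log d\rceil\leq L/2$. In that case $L'\geq A_0$ and
$B\geq A_0L'$, so \eqref{eq:orbits} applies. Altogether at most
$(\lambda(C)+2\delta)B^2$ values of $\gamma$ satisfy
$\gamma y\in C^*$. Integration in $y$ proves \eqref{eq:major}.

\smallskip
\emph{Two nearby visits.}
Apply Theorem~\ref{thm:general} again, now with
$\varepsilon=c\tau/(30J)$. The resulting set $\cE_L$ consists of at most
$M^{c\tau/5}$ arcs. Put $\Delta=(3M)^H2^{-L}$. For $1\leq h\leq H$ and
centres $v,v'$ of these arcs, let
\[
 \cK(h,v,v')=\{k\in(M,2M]:\|P_h(k)v-v'\|\leq2\Delta\}.
\]
Discard also the members of every such set that has at most
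$M^{1-c\tau/2}$ elements. This removes $o(M)$ further integers.

Consider a set $\cK=\cK(h,v,v')$ with more elements. For distinct
$k,k'\in\cK$, the point $v$ is within $4\Delta$ of a rational whose
denominator divides $P_h(k)-P_h(k')$. This difference is nonzero and at
most $(3M)^H$ in absolute value. Since $8\Delta<(3M)^{-2H}$, all these
rationals are equal, say to $u$. Thus $P_h$ is constant modulo $d(u)$ on
$\cK$, and Lemma~\ref{lem:congruence} gives $d(u)\leq M^\tau$.

Fix $x\in\T$ and write $y_k=k!\,x$. Suppose that $k$ is not discarded
and that $y_k,y_{k+h}\in\cE_L$ for some $1\leq h\leq H$. Then
$k\in\cK(h,v,v')$, where $v,v'$ are the centres of arcs containing these
two points. By the preceding paragraph, $\|y_k-u\|\leq5\Delta$ for some
$u$ with $d(u)\leq M^\tau$. Consequently,
\begin{equation}\label{eq:shadow}
 \|y_{k+j}-P_j(k)u\|\leq5(3M)^J\Delta\leq2^{-L/2}
 \qquad(0\leq j\leq J),
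\end{equation}
where $P_0=1$.

\smallskip
\emph{Counting visits.}
Call $k\in(M,2M]$ \emph{special} if it is not discarded and
$y_k\in(C\cap\cE_L)\setminus C^*$. Consider a block of $J$ consecutive
integers. Suppose that it contains special integers $k$ and $k+h$ with
$1\leq h\leq H$, and take the first such $k$. By \eqref{eq:shadow}, the
points $y_k$ and $y_{k+h}$ are major, with rationals $u$ and $P_h(k)u$.
Both rationals are exceptional, because the two points lie in
$C\setminus C^*$. Since $k$ is not discarded, $d(u)\leq D_1$. A product
of at least $D_1$ consecutive integers is divisible by $d(u)$, so
\eqref{eq:shadow} gives
\[
 \|y_{k+j}\|\leq2^{-L/2}\qquad(D_1\leq j\leq J).
\]
These points are not in $C$.

Thus, whether or not such a pair exists, the block contains at most
$J/H+1+D_1\leq3\delta J$ special integers. This holds for every $x$.
If $y_k\in C$, then $k$ is special, or $k$ is discarded, or
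$y_k\in C\setminus\cE_L$, or $y_k\in C^*$. Each $\nu_k$ is invariant.
Integrating in $x$ and using \eqref{eq:measures} and \eqref{eq:major},
we obtain
\[
 \frac1M\sum_{M<k\leq2M}\nu_k(C)
 \leq3\delta+\delta+(\lambda(C)+\delta)+(\lambda(C)+2\delta)+o(1),
\]
uniformly in $\nu$. Let $M\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factorials}]
Let $I$ be the set of convex combinations of $\lambda$ and $\delta_0$.
By a diagonal argument, it suffices to show that
$\{k:\nu_k\notin\mathcal N\}$ has density zero for every weak-$*$ open
neighbourhood $\mathcal N$ of $I$. The complement of $\mathcal N$ is
covered by finitely many closed convex sets disjoint from $I$. If the
assertion fails, one of them, say $\mathcal D$, contains $\nu_k$ for at
least $\theta M$ values of $k\in(M,2M]$, for some $\theta>0$ and
infinitely many $M$.

The averages of these $\nu_k$ have a limit point $\rho\in\mathcal D$,
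which is invariant. By Proposition~\ref{prop:factorials},
$\rho(O)\leq2\lambda(O)/\theta$ for every open arc $O$ whose closure
avoids $0$. Hence $\rho-\rho(\{0\})\delta_0$ is invariant and absolutely
continuous. It is a multiple of $\lambda$, since $\lambda$ is ergodic
under multiplication by $p$. Thus $\rho\in I$, a contradiction.
\end{proof}

\subsection{Measurable recurrence}

\begin{proposition}\label{prop:spectral}
Let $\cK\subset\N$ have positive upper density, and let $\sigma$ be a
finite positive Borel measure on $\T$. Then
\[
 \sup\{\operatorname{Re}\widehat\sigma(k!\,p^mq^n):
 k\in\cK,\ m,n\geq1\}\geq\sigma(\{0\}).
\]
\end{proposition}

\begin{proof}
We may assume that $\sigma$ is a probability measure. Average its images
under multiplication by $p^mq^n$ over $1\leq m,n\leq B$, and let $\nu$ be
a limit point as $B\to\infty$. Then $\nu$ is invariant, and each
$\operatorname{Re}\widehat\nu(k!)$ with $k\in\cK$ is at most the supremum
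in the statement. By Theorem~\ref{thm:factorials}, there is a sequence
of $k\in\cK$ along which $\nu_k\to(1-t)\lambda+t\delta_0$ for some $t$.
Along it,
\[
 \widehat\nu(k!)=\widehat{\nu_k}(1)\longrightarrow t.
\]
The set $\{0\}$ is closed and is fixed by every multiplication.
Therefore $t\geq\nu(\{0\})\geq\sigma(\{0\})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma$ be the spectral measure of $1_A$, so that
$\widehat\sigma(r)=\mu(A\cap T^{-r}A)$. The mean ergodic theorem gives
$\sigma(\{0\})\geq\mu(A)^2$, and the first assertion follows from
Proposition~\ref{prop:spectral}. The proposition also shows that a
positive measure whose Fourier coefficients vanish on $R$ has no atom
at $0$. By the criterion of Kamae and Mend\`es France~\cite{KMF}, a set
with this property is a van der Corput set.
\end{proof}

\subsection{Topological and combinatorial consequences}

\begin{corollary}\label{cor:combinatorial}
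Let $\cK\subset\N$ have positive upper density, and put
\[
 R_{\cK}=\{k!\,p^mq^n:k\in\cK,\ m,n\geq1\}.
\]
Then Theorem~\ref{thm:main} holds for $R_{\cK}$, and $R_{\cK}$ is a set
of topological recurrence. Every set of integers of positive upper
Banach density contains two elements whose difference lies in
$R_{\cK}$. In particular, the Cayley graph of $\Z$ generated by
$R_{\cK}$ has infinite chromatic number.
\end{corollary}

\begin{proof}
The preceding proof applies to $R_{\cK}$ without change. A minimal
system carries an invariant probability measure of full support, which
gives topological recurrence. The statement on differences follows from
Furstenberg's correspondence principle. In a finite colouring of $\Z$,
some colour class has positive upper Banach density, which gives the
last assertion.
\end{proof}

\end{document}
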